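\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[nilpotent fixed point free action]{fixed point free action of a nilpotent group\\ on a group of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20D10, 20D15, 20D45}
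\keywords{noncoprime action, fixed point free action, Fitting height, Weil module}

\begin{abstract}
Let a nilpotent group $A$ act on a group $G$ of odd order with $C_G(A)=1$. We prove that the Fitting height of $G$ is at most the number of prime factors of $|A|$, counted with multiplicity. Neither coprimeness nor the existence of regular orbits is assumed. The bound is attained for every $A$, and it settles the noncoprime Fitting height conjecture for groups of odd order.
\end{abstract}

\maketitle

\section{introduction}

Let a finite group $A$ act on a finite solvable group $G$. A scarcity of fixed points limits the Fitting height $h(G)$ in terms of $\ell(A)$, the length of a longest chain of subgroups of $A$. For solvable $A$ this is the number of prime factors of $|A|$. The central problem of the subject is the following.

\begin{conjecture*}
Suppose that $C_G(A)=1$. If $(|G|,|A|)=1$ or if $A$ is nilpotent, then $h(G)\le\ell(A)$.
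\end{conjecture*}

In the coprime case Berger \cite{Be} proved this for most nilpotent $A$, and Turull \cite{T86} proved it for actions with regular orbits. Under the latter hypothesis Ercan, G\"ulo\u{g}lu, K{\i}zmaz and Revin \cite{EGKR} obtained the corresponding bound for the $p$-length. The coprime case has recently been completed by Turull and Yang \cite{TY}.

Much less is known without coprimeness. By Bell and Hartley \cite{BH} there is no bound unless $A$ is nilpotent. For nilpotent $A$ Dade \cite{Da} gave an exponential bound, and for cyclic $A$ Jabara \cite{Ja} gave a quadratic one. For $G$ of odd order, Ercan and G\"ulo\u{g}lu proved the conjecture when $A$ is abelian of squarefree exponent prime to $6$ \cite{EG08}, and recently when $A$ is cyclic \cite{EG}. We remove all restrictions on the nilpotent group $A$.

\begin{theorem}\label{A}
Let a nilpotent group $A$ act on a group $G$ of odd order. If $C_G(A)=1$, then $h(G)\le\ell(A)$.
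\end{theorem}

The order of $A$ may be even, and the bound is attained for every $A$ (Example \ref{ex}). The proof also tolerates fixed points. As in \cite{EG,GE}, let $\mathbf c(G;A)$ be the number of factors of an $A$-composition series of $G$ on which $A$ acts trivially.

\begin{theorem}\label{B}
Let a nilpotent group $A$ act on a group $G$ of odd order and normalize a Sylow system of $G$. Then $h(G)\le\ell(A)+\mathbf c(G;A)$.
\end{theorem}

We do not settle the conjecture for groups of even order. For these we obtain only the following, where $\ell_2$ is the $2$-length.

\begin{corollary*}
If a nilpotent group $A$ acts on a solvable group $G$ and $C_G(A)=1$, then $h(G)\le\ell(A)+2\ell_2(G)$.
\end{corollary*}

From Turull and Yang, through the account in \cite{EG}, we take the plan of comparing the stabilizers in $A$ of weights on successive terms of a tower. Two things obstruct this plan here. First, a $p$-group may have long orbits on a module in characteristic $p$ and only short ones on its dual. We therefore measure a weight by a finer invariant, its depth. Section 2 contains the orbit lemmas that control it, one of which rests on a theorem of Kov\'acs on matrix semigroups, and Section 3 applies them to the abelian terms of a tower. Second, the depth has to be carried across the nonabelian terms. This is done in Section 5 with the help of the results on Weil modules in Section 4. The theorems are proved in Section 6.

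Groups act on the right. If $X$ is nilpotent, $X_\pi$ is its Hall $\pi$-subgroup. We put $\ell(X:Y)=\ell(X)-\ell(Y)$ and $\ell_X(u)=\ell(X:C_X(u))$. A bar denotes extension of scalars to an algebraic closure. Throughout, $A$ is nilpotent, $p$ and $q$ are distinct odd primes, $k=\overline{\F}_p$ and $X_\circ=X_{\{p,q\}'}$.

\section{orbits of nilpotent groups}

In this section $E$ is a nilpotent $q'$-group and $M$ is a finite $\F E$-module, where $\F$ is a finite field of characteristic $q$. We call $u\in M$ \emph{regular} if $C_E(u)=C_E(M)$.

Write $M=M_1\oplus\dots\oplus M_t$, where $M_1$ is generated by $u_1$ (possibly zero) and the other summands are irreducible. Choose $u_i\in M_i$ in turn, from any prescribed spanning set, so that whenever possible $u_i$ is not killed by the annihilator of $u_1+\dots+u_{i-1}$. In the submodule generated by $u=\sum u_i$, each irreducible module occurs either as often as in $M$ or as often as in $\F E$. Hence every cyclic submodule $R$ of $\overline M$ satisfies
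\begin{equation}\label{greedy}
|u^E|\ge\dim R,\quad\text{with strict inequality if } C_R(E)=0 .
\end{equation}

\begin{lemma}\label{orb}
\begin{enumerate}
\item[(a)] Given a vector $u_S\in M$ for each Sylow subgroup $S$ of $E$, there is $u\in M$ with $C_S(u)\le C_S(u_S)$ for all $S$.
\item[(b)] $M$ has a regular vector if $|E|$ is odd, or if $M$ is symplectic and $q>3$. If $M$ is symplectic and $q=3$, then $M\oplus M$ has one.
\item[(c)] If $\overline M$ contains $\Ind_B^EL$ with $L$ irreducible, then $\ell_E(u)\ge\ell(E:B)$ for some $u\in M$, with strict inequality if $L$ is nontrivial.
\item[(d)] If $M$ is irreducible, there is an idempotent $\epsilon\in\F E$, fixed by the involution $g\mapsto g^{-1}$, such that $M\epsilon\ne0$ and $\epsilon g=\epsilon$ for every $g\in E$ fixing a nonzero vector of $M\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to treat two direct factors $E_1,E_2$ and an irreducible $M$. Over its endomorphism field $M=M_1\otimes M_2$, and $C_{E_i}(u)$ is the pointwise stabilizer of the support of $u$ in $M_i$. Any two subspaces of dimension at most $\min\dim M_i$ lie in the supports of a single tensor.

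(b) By (a) we may take $E$ to be an $s$-group. If $s$ is odd, we may assume that $M$ is irreducible. Either $E$ acts as a cyclic group, or $M=M_1\oplus\dots\oplus M_s$ is induced from a maximal subgroup. In the second case let $u_1\in M_1$ be regular, with conjugates $u_i\in M_i$. As $-u_1\notin u_1^E$, the vector $u_1-u_2-\dots-u_s$ is regular.

If $s=2$, then $E$ acts as a subgroup of $S\wr\operatorname{Sym}(n)$, where $S$ is a Sylow $2$-subgroup of $SL_2(q)$ \cite{CF}. The group $S$ has at least three regular orbits on $\F_q^2$ if $q>3$, and on $\F_q^2\oplus\F_q^2$ if $q=3$. By the usual induction on blocks, every permutation $2$-group admits a $3$-colouring with trivial stabilizer. The claim follows.

(c) Apply \eqref{greedy} to each Sylow subgroup and use (a).

(d) Work over the endomorphism field of $M$. If $M$ is not self-dual, let $0\ne u\in M$ and let $\epsilon_1$ be a $C_E(u)$-equivariant projection onto the line of $u$. Take for $\epsilon$ the sum of $\epsilon_1$ and its image under the involution. If $M$ is unitary or orthogonal, take the orthogonal projection onto a nondegenerate line. If $M$ is symplectic, then $E$ acts as a $2$-group. By \cite{CF} it permutes the $2$-dimensional summands of an orthogonal decomposition, and the stabilizer of each summand acts semiregularly on it. Take the projection onto one of them.
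\end{proof}

The next lemma finds a small stabilizer inside the support of a given function. It uses a theorem of Kov\'acs \cite{Ko}: if $K$ is a field of characteristic different from $q$, then in the semigroup algebra over $K$ of the multiplicative semigroup $M_n(\F)$, the ideal spanned by the singular matrices has an identity element. Taking tensor products, the same holds for the nonunits of any finite semisimple $\F$-algebra.

\begin{lemma}\label{kov}
Let $\F=\F_q$, and let $\kappa_1,\dots,\kappa_t\colon M\to k^\times$ be characters having the same annihilator $\{\rho\in\F E:\kappa_i(M\rho)=1\}$. If $\xi$ is a nonzero linear combination of them, there is $u\in M$ with $\xi(u)\ne0$ and $C_E(u)\le C_E(\kappa_1)$.
\end{lemma}

\begin{proof}
Let $S$ be a Sylow $s$-subgroup of $E$ and $R=\F S$. Let $\mathfrak l$ be the common annihilator in $R$, a left ideal, and let $I$ be its right annihilator. The group $S$ permutes the right ideals of $R$ by left multiplication.

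\emph{Step 1. $I$ has a complementary right ideal $I'$ whose stabilizer in $S$ stabilizes $I$.}

For $\alpha\in\Hom_R(R,I)$ let $n(\alpha)$ be the number of $S$-translates of $I$ on which $\alpha$ is bijective. Let $\psi\colon\End_R(I)\to\overline\F_s^{\,\times}$ be the additive character given by the reduced trace, and consider $\sum_\alpha n(\alpha)\psi(\alpha|_I)$. A translate $I''\ne I$ contributes zero, since $\psi(\alpha|_I)$ is nontrivial on the maps vanishing on $I''$. The contribution of $I$ is a power of $q$ times $\sum_{\alpha\in\Aut_RI}\psi(\alpha)$. This is a product of the classical Gauss sums $(-1)^nQ^{n(n-1)/2}$ of groups $GL_n(Q)$, so it is nonzero. Thus $s\nmid n(\alpha)$ for some $\alpha$. The stabilizer of $\ker\alpha$ then fixes a translate of $I$ complementary to $\ker\alpha$, and the claim follows.

Write $I=\epsilon_SR$ and $I'=(1-\epsilon_S)R$ with $\epsilon_S$ idempotent, so that $\mathfrak l=R(1-\epsilon_S)$. Put $R_S=\epsilon_SR\epsilon_S$ and $M_0=M\prod_S\epsilon_S$. Since $\kappa_i(u\epsilon_S)=\kappa_i(u)$, the function $\xi$ is nonzero on $M_0$, and $\kappa_i(M_0\rho)\ne1$ for $0\ne\rho\in R_S$.

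\emph{Step 2. Some $u\in M_0$ with $\xi(u)\neq0$ has zero annihilator in every $R_S$.}

The semigroup algebras $k[R_S]$ act on $k[M_0]$ and commute with each other. Let $\eta_S\in k[R_S]$ be the identity given by Kov\'acs' theorem, and regard $\xi$ as $\sum\xi(u)[u]\in k[M_0]$. The kernel of a nonunit of $R_S$ contains some $M_0\rho$ with $\rho\ne0$, and $\xi$ sums to zero on each coset of $M_0\rho$. Hence $\xi\eta_S=0$. If $u$ has a nonzero annihilator in $R_S$, then $u=u\sigma$ for a nonunit $\sigma$, and so $[u]\eta_S=[u]$. Thus $\prod(1-\eta_S)$ fixes $\xi$ and kills all such $[u]$.

Finally let $g\in S$ fix the vector $u$ of Step 2. Then $\epsilon_S(g-1)R\epsilon_S=0$, so $\epsilon_S(g-1)=0$ and $g-1\in I'$. Therefore $g$ stabilizes $I'$, and hence $I$. Now $(g-1)\epsilon_S\in I\cap I'=0$. So $g-1\in\mathfrak l$, and $g$ fixes $\kappa_1$.
\end{proof}

For the Sylow $q$-subgroup we need a different argument.

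\begin{lemma}\label{aff}
Let $S$ be a $q$-group acting transitively on a set $J$, and let $Y=\F_q[J]$. Let $YS$ act on a set, and let $v$ be a point moved by the sum of $J$. Then some point of $v^Y$ has an $S$-orbit of length at least $|J|$. If none has a longer one, then $C_S(j)$ fixes $v^Y$ pointwise for some $j\in J$.
\end{lemma}

\begin{proof}
First let $R\le C_q\wr\operatorname{Sym}(J)$ be a $q$-group which is transitive on $J$, acting affinely on $\F_q^J$. If $C_R(j)$ acts trivially on the $j$th coordinate, then $R$ has a fixed point. We claim that otherwise $R$ has an orbit of length greater than $|J|$.

This is clear if $|J|=1$. If $|J|=q$ and the claim fails, then $R$ is elementary abelian, and so of order $q^2$. At most $q^2<q^q$ points then have a nontrivial stabilizer, a contradiction. If $|J|>q$, let $R_1\ge C_R(j)$ be a maximal subgroup, with orbits $J_1,\dots,J_q$. By induction $R_1$ has an orbit $O$ of length at least $|J|$ on $\F_q^{J_1}$. If $O=\F_q^{J_1}$, then $|O|>|J|$. Otherwise take a point whose first block lies in $O$ and whose second block lies outside the conjugate of $O$. Its stabilizer lies in $R_1$, which proves the claim.

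Let $S_1$ be the stabilizer of $v^Y$ in $S$. The sum of some $S_1$-orbit $J_1\subseteq J$ moves $v$, so $Y_1=\F_q[J_1]$ is semiregular on $v^Y$. Fix $j\in J_1$. Let $\Delta\subseteq v^Y$ be a $Y_1$-orbit, $R$ its stabilizer and $J'=j^R$. Then $R$ acts as above on $\Delta/\F_q[J_1\setminus J']\cong\F_q^{J'}$. If there is a fixed point, take it as the origin; then the basis vector $e_j$ has stabilizer $C_R(j)$. In either case we get an $S$-orbit of length at least $|S:C_R(j)|\ge|J|$.

Suppose there is no longer orbit. Then for every $\Delta$ a fixed point exists and $C_R(j)=C_S(j)$. Moreover $C_S(j)$ fixes every point of $\Delta$ lying over $\pm e_j$ or over some $e_j-e_i$ with $i\neq j$. These points span $\Delta$ affinely.
\end{proof}

\section{the abelian terms of a tower}

\begin{definition}
Let $V$ be an $A$-module in characteristic $p$. Put $\delta(V)=1$ if $C_V(A_{p'})=0$, that is, if $C_V(A)=0$, and put $\delta(V)=0$ otherwise. For $0\ne v\in V$ let $m(v)$ be the largest $\ell(A_p:C)$ such that some $C$-invariant linear form $\varphi$ on the $A_p$-submodule generated by $v$ has $(\tr_C^{A_p}\varphi)(v)\ne0$. Here $\tr$ is the relative trace. The \emph{depth} of $v$ is
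\[d(v)=\ell_{A_{p'}}(v)+m(v).\]
\end{definition}

These numbers do not change under field extension, and $d(v)\le\ell(A)$.

Let $A$ act on an elementary abelian $q$-group $Y$ and let $\kappa\ne1$ be a character of $Y$. Then $m(\kappa)$ and $d(\kappa)$ are defined with $q$ in place of $p$. By duality $Y/\bigcap_{a\in A_q}\ker\kappa^a$ contains a transitive permutation module $\F_q[J]$ for $A_q$, with $|J|=q^{m(\kappa)}$ and with $\kappa$ nontrivial on the sum of $J$. If a character of $\F_q[J]$ is nontrivial on this sum, its stabilizer in $A_q$ fixes a point of $J$. In particular $\ell_A(\kappa)\ge d(\kappa)$.

For a $k[YA]$-module $V$ we write $V_\kappa$ for a weight space and $v_\kappa$ for the component of $v$ in it.

\begin{lemma}\label{loc}
Let $v\in V$, and let $v'$ be the sum of the $v_\nu$ with $\nu\in\kappa^{A_q}$. Let $\varphi$ be a linear form which vanishes on $V_\nu$ for $\nu\notin\kappa^{A_p}$, with $\varphi(v_\kappa)\ne0$. Call $y\in Y$ suitable if $\varphi(vy)\ne0$ and $C_{A_\circ}(vy)\le C_A(\kappa)$.
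\begin{enumerate}
\item[(a)] Some suitable $y$ satisfies $C_{A_{p'}}(vy)\le C_A(v')$.
\item[(b)] Some suitable $y$ satisfies $\ell_{A_q}(vy)\ge m(\kappa)$, with strict inequality unless $C_{A_q}(\kappa)$ fixes $v_\kappa$. For such $y$ we have $\ell_{A_{p'}}(vy)\ge\ell_{A_\circ}(\kappa)+m(\kappa)+\delta(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $E$ be the stabilizer of the orbit $vY$ in $A_\circ$. It has a fixed point there, so $vY\cong Y/C_Y(v)$ as $E$-sets. Let $\Xi$ be generated by the characters $\nu\kappa^{-1}$ with $\nu\in\kappa^{A_q}$ and $v_\nu\ne0$. Put
\[\xi(y)=\varphi(vy)\sum_{\theta\in\Xi}\theta(y).\]
In additive notation $\xi$ is a combination of characters $\kappa(b+\rho)$, where $b\in A_p$ and $\rho$ lies in the augmentation ideal of $\F_qA_q$. Each $b+\rho$ is a unit commuting with $E$, so all these characters have the annihilator of $\kappa$ in $\F_qE$.

If $\kappa(b+\rho)=\kappa$, then $\kappa b^i=\kappa(1-\rho)^i$ for all $i$, and so $b$ fixes $\kappa$. Hence $\kappa$ occurs in $\xi$ with coefficient $\varphi(v_\kappa)\ne0$. Lemma \ref{kov} now gives a suitable $y$ on which $\Xi$ is trivial. Then $v'y$ is a multiple of $v'$, and it is fixed by $C_{A_{p'}}(vy)$.

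(b) Apply Lemma \ref{aff} to $\F_q[J]$ and $v'$, and then apply (a). If Lemma \ref{aff} yields no longer orbit, some $C_{A_q}(j)$ fixes the orbit of $v'$ under $\F_q[J]$ pointwise. It therefore fixes the restriction of $\kappa$ to $\F_q[J]$, and is its full stabilizer. So $C_{A_q}(\kappa)$ fixes $v'$, and hence $v_\kappa$.

If $\ell_{A_{p'}}(vy)=\ell_{A_\circ}(\kappa)+m(\kappa)$, then $C_{A_{p'}}(\kappa)$ fixes $v_\kappa$. The sum of the $A_{p'}$-conjugates of $v_\kappa$ is then nonzero, and $\delta(V)=0$.
\end{proof}

\begin{proposition}\label{ab}
If $\kappa\neq 1$ is a weight of $Y$ on $V$, then every $Y$-invariant spanning subset of $V$ contains a vector of depth at least $d(\kappa)+\delta(V)$.
\end{proposition}

\begin{proof}
Let $C=C_{A_p}(\kappa)$ and let $\varphi_0\ne0$ be a $C$-invariant form on $V_\kappa$. Choose $v$ in the subset with $\varphi_0(v_\kappa)\ne0$, and apply Lemma \ref{loc}(b) with $\varphi=\tr_C^{A_p}\varphi_0$.
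\end{proof}

\section{weil modules}

Let $Y$ be an $\F_q$-space with an alternating form $f$. Let $\cH(Y)=Y\times\F_q$ with product $(y,z)(y',z')=(y+y',z+z'+\frac12f(y,y'))$. We identify $y$ with $(y,0)$ and fix a nontrivial character $\zeta$ of $\F_q$.

Let a $q'$-group $D$ act on $Y$ by isometries, and let $v\ne0$ lie in an $\cH(Y)D$-module over $\zeta$. Let $E$ be the stabilizer in $D$ of $v\cH(Y)$. Moving $v$ within this orbit, we may assume that $E$ fixes $v$. The image $X$ in $Y$ of the stabilizer of $v$ is then an $E$-invariant isotropic subspace, and by coprime action
\begin{equation}\label{stab}
C_D(vy)=C_E(y+X)\qquad(y\in Y).
\end{equation}

From now on $f$ is nondegenerate. The irreducible $\cH(Y)$-module over $\zeta$ extends to the Weil module $\omega_Y$ of $\cH(Y)Sp(Y)$. This holds over any large enough field, or complete discrete valuation ring, in which $q$ is invertible. We use the following facts; see \cite{Ge}.
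\begin{itemize}
\item Orthogonal sums correspond to tensor products.
\item The elements of $Y$ form a basis of $\End\omega_Y$, permuted by $Sp(Y)$.
\item If $Y\ne0$, both eigenspaces of $-1$ are nonzero.
\item If a group of odd order preserves two complementary isotropic subspaces, it acts on $\omega_Y$ as on the permutation module of one of them.
\end{itemize}
The second fact has a consequence going back to Hall and Higman \cite{HH}. If an $s$-group is semiregular on $Y\setminus0$, then in residue characteristic $s$ at most one indecomposable summand of $\omega_Y$ is not free.

\begin{lemma}\label{span}
Let a $p$-group $D$ act on $Y$ by isometries, and let $\overline Y$ contain $\Ind_B^D\beta$ with $\beta$ linear. There is $C\le D$ with $\ell(D:C)\ge\ell(D:B)$, strictly if $\beta\ne1$, which has the following property over $k$. For $0\ne w\in\omega_Y$ and any proper affine subspace $\mathcal A$ of $Y$, there are $y\notin\mathcal A$ and a $C$-invariant form $\varphi$ with $(\tr_C^D\varphi)(wy)\ne0$.
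\end{lemma}

\begin{proof}
Write $Y$ as an orthogonal sum of minimal nondegenerate submodules $Y_i$. Call $u\in Y_i$ admissible if $\omega_{Y_i}$ has a nonzero summand induced from a subgroup of $C_D(u)$. If $Y_i$ is a sum of two isotropic submodules, every vector is admissible by Lemma \ref{orb}(b).

Otherwise $Y_i$ is irreducible. Since $p$ is odd, Clifford theory writes $Y_i$ as an orthogonal sum of conjugates of a subspace $U$ whose stabilizer acts on it as a semiregular cyclic group. One eigenspace of $-1$ on $\omega_U$ is free for this cyclic group. Tensor it with the opposite eigenspaces for the other conjugates of $U$. The result generates a summand induced from $C_D(U)$. So the admissible vectors span $Y_i$.

By \eqref{greedy} and Mackey's formula, $\omega_Y$ has a summand induced from a subgroup $C$ of the required index. Hence the space $\Psi$ of all forms $\tr_C^D\varphi$ is nonzero.

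Suppose that every function $y\mapsto\psi(wy)$, $\psi\in\Psi$, is supported on a hyperplane $f(y,u)=c$. As $Y$ spans $\End\omega_Y$, the tensors $w\otimes\psi$ are eigenvectors of $u$ with a common eigenvalue. So $u$ acts on $\Psi$ as a scalar. The vectors with this property form a nonzero isotropic submodule $I$. Let $I'$ be an isotropic submodule dual to $I$. The operator $\sum_{y\in I'}y$ commutes with $D$ and so preserves $\Psi$. But it takes an eigenvector of $I$ to a vector with nonzero components in all weight spaces of $I$, a contradiction.
\end{proof}

\begin{definition}
A \emph{plane} is a symplectic $\F_q$-space $U$ together with a commutative semisimple algebra $F\le\End U$ such that $U$ is free of rank one over $F$ and the following hold. The algebra $F$ is closed under the adjoint $*$ and has dimension $2$ over the field $F_0$ of self-adjoint elements. The cyclic group $T=\{t\in F:tt^*=1\}$ is not a $2$-group.
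\end{definition}

Put $Q=|F_0|$. Either $F$ is a field and $|T|=Q+1$, or $F\cong F_0\times F_0$ and $|T|=Q-1$. In both cases $Q\ge5$. The character of $T$ on $\omega=\omega_U$ is the regular character minus, respectively plus, the character $\chi_0$ of order $2$ \cite{Ge}. Let $\sigma$ be a set of primes not containing the residue characteristic. By the remark above,
\begin{equation}\label{reg}
\text{the weight space $\omega_\mu$ of $T_\sigma$ is the regular $T_{\sigma'}$-module unless }\mu=\chi_0|_{T_\sigma}.
\end{equation}

Consider an automorphism of $(F,*)$ of prime order $s$. If $s$ is odd, write $Q=Q_1^s$. The $s'$-part of $(Q\pm1)/(Q_1\pm1)$ is odd, greater than $1$ and prime to $Q_1\pm1$. So the automorphism moves an element of $T$ of odd prime order different from $s$. The same holds for $s=2$, except when $F$ is split, $Q=Q_1^2$, and the automorphism acts on $T$ as $t\mapsto t^{\pm Q_1}$ with $Q_1\pm1$ a power of $2$. We call this involution \emph{exceptional}. It is not a square in $\Aut(F,*)$, so it is the only nontrivial automorphism which can centralize $T_{2'}$. It inverts every proper subgroup of $T_2$, but not $T_2$.

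Let a nilpotent group $N$ act on $U$ and normalize $F$. We write
\[B_1=C_N(F)\le B'=C_N(T_{2'}).\]
Let $\pi$ be the set of odd primes $r$ such that $N$ moves an element of order $r$ in $T$. By nilpotency the isometries in $B_1$ act as elements of $T_{\pi'}$. If $B'=B_1$, then $N/B_1$ is faithful on $T_\pi$, and its Sylow $p$-subgroup is faithful on $T_{\pi\setminus\{p\}}$.

\begin{lemma}\label{row}
Let $Y$ be an orthogonal sum of planes, permuted transitively by a nilpotent $\{p,q\}'$-group $D$ acting by isometries. Let $U$ be one of them, and form $B_1,B'$ in $H=N_D(U)$. Put $C=C_H(U)$ and $b=\ell(B_1:C)$. Let $V$ be a $k[\cH(Y)D]$-module over $\zeta$ and let $0\ne v\in V$. Then
\[\ell_D(vy)\ge\ell(D:B')+b\]
for some $y\in Y$. The inequality can be made strict if $B'=B_1$, $b\le1$ and $C_V(D)=0$.
\end{lemma}

\begin{proof}
By \eqref{stab} and Lemma \ref{orb}(a) we may treat $D_{2'}$ and $D_2$ separately. Let $\Omega$ be the orbit of $v$ under $\cH(Y)D$.

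An element of $E$ which is trivial on $Y/X$ is trivial on $X\le X^\perp\cong(Y/X)^*$, and hence on $Y$. So by Lemma \ref{orb}(b) the stabilizer of some $vy$ in $D_{2'}$ lies in $C_D(Y)\le C$. If this stabilizer equals $C_{2'}$, then $C_{2'}$ is normal in $\cH(Y)D$ and acts trivially on $\Omega$.

Let $\chi_1$ be the trivial character of $T$ if $H\ne B_1$, and a faithful one otherwise. Let $\mu\ne\chi_1|_{T_{2'}}$ be a faithful character of $T_{2'}$. Let $\mathcal O$ be a large $2$-adic ring. The conjugates of $T$ act through their Weil operators on the $\zeta$-part of $\mathcal O\Omega$. Let $\Lambda=\omega_\mu\otimes\Lambda'$ be the summand on which $T_{2'}$ acts by $\mu$ and its other conjugates act by the conjugates of $\chi_1$.

The stabilizer of $\Lambda$ is $B'$, so $\Ind_{B'_2}^{D_2}\Lambda$ is a summand of $\mathcal O\Omega$. By \eqref{reg} the restriction of $\Lambda$ to $(B_1)_2$ is induced from $C_2$. Transitive permutation modules of $2$-groups are indecomposable over $\mathcal O$. Hence $\Lambda$ is a permutation module for $B'_2$ with orbits of length at least $|B_1:C|_2$. Each of these gives a $D_2$-orbit on $\Omega$ which is $|D_2:B'_2|$ times as long. This proves the inequality.

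Suppose that $B'=B_1$, $b\le1$, and the inequality is never strict. Then $C$ acts trivially on $\Lambda$, and so on $\Lambda'$. Since $\cH(Y)D$ is a $p'$-group, the span of $\Omega$ in $V$ lifts to a submodule of the permutation module in characteristic $0$. In this lift, the part on which the other conjugates of $T$ act by the conjugates of $\chi_1$ has the form $\omega\otimes V_1$, where $V_1\neq0$ and $C$ centralizes $V_1$.

Every character of $B_1/C$ is the restriction of a weight $\chi\ne\chi_1$ of $T$ on $\omega$ with $C_H(\chi)=B_1$. Indeed, if $H\ne B_1$, take $\chi$ faithful on $T_\pi$. If $H=B_1$, there are at least three extensions to $T$, or there are two and $\chi_0,\chi_1$ differ on $B_1$. So $B_1$ has a nonzero fixed vector in some $\omega_\chi\otimes V_1$. The conjugates of this space are independent and its stabilizer is $B_1$. Thus $C_V(D)\ne0$.
\end{proof}

To pass from one nonabelian term to the next we need idempotents which are compatible with the Frobenius map and with duality. Let $N$ be a nilpotent group of similitudes of a plane $U$ which normalizes $F$, with $U$ irreducible under $F$ and $N$. Let $H$ be the subgroup of isometries. Let $\mathcal B$ be the sum of the blocks of $\F_p[\cH(U)]$ on which the centre of $\cH(U)$ acts nontrivially, so that $\End\omega$ is a summand of $\overline{\mathcal B}$. The group
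\[\Sigma=N\times\langle\phi\rangle\times\langle*\rangle\]
acts on $\overline{\mathcal B}$, where $\phi$ is the Frobenius map on coefficients and $*$ inverts group elements. We identify $T$ with its Weil operators. As $SL_2(Q)$ is perfect, these are fixed by $\phi$, inverted by $*$ and permuted naturally by $N$.

Call a nonzero idempotent $e\in\End\omega$ \emph{separated} if its $\Sigma$-conjugates are equal or orthogonal and those in $\End\omega$ do not sum to $1$. These conjugates then span $\overline{\mathcal K}_e$ for a commutative semisimple algebra $\mathcal K_e\le\mathcal B$. The unitary elements of odd order in $\mathcal K_e$ act on $e$ by a character $\chi_e$.

\begin{lemma}\label{desc}
There is a separated idempotent $e$ with $C_H(\chi_e)\le B'$, the inclusion being proper if $1\ne B'\le H$.
\end{lemma}

\begin{proof}
For separated $e$, let $F^e$ be the summand of $\mathcal K_e$ belonging to the $\langle\phi,*\rangle$-orbit of $e$. It is quadratic over its field of self-adjoint elements, and its unitary group $T^e$ has order divisible by $q$. So the remarks on automorphisms of $F$ apply to $F^e$. Every $h\in C_H(\chi_e)$ stabilizes $F^e$ and centralizes $T^e_{2'}$. In particular $h\sigma$ fixes $e$ for some $\sigma\in\langle\phi,*\rangle$.

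\emph{Step 1. There is a separated $e$ with $C_H(\chi_e)\le B_1$.}

Let $\mu$ be a character of $T_{p'}$ which is faithful if $B'\ne B_1$ and has kernel $T_2$ otherwise. By \eqref{reg}, $\omega_\mu\cong kT_p$. Consider the decompositions of $1\in\End\omega_\mu$ into orthogonal idempotents permuted regularly by $T_p$. The connected unipotent group $(kT_p)^\times/k^\times T_p$ permutes these decompositions regularly, and the stabilizer $\Sigma_\mu$ of $(\zeta,\mu)$ acts compatibly.

A $p$-element of $H$ centralizing $T_{\{2,p\}'}$ lies in $T_p$. So the torsion subgroup of $\Sigma_\mu$ acts as a $p'$-group, and its fixed points form a nonempty orbit of a connected group. By the Lang--Steinberg theorem \cite{St}, some decomposition is $\Sigma_\mu$-invariant. On it $\Sigma_\mu$ induces a nilpotent group of affine maps of $T_p$. We can therefore choose a member $e$ whose stabilizer induces a $p$-group on $T_p$. This $e$ is separated, since its conjugates lie in weight spaces of characters having the order of $\mu$.

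Every $h\in C_H(\chi_e)$ centralizes $T_{\{2,p\}'}$. Its $p$-part lies in $T_p$, and its $p'$-part centralizes $T_p$ by the choice of $e$. So $h\in B'$. If $h\notin B_1$, then $h$ is exceptional on both $F$ and $F^e$. As $h$ does not invert $T_2\le T^e$, we get $T_2=T^e_2$. Thus $|T|=Q_1^2-1$ and $|T^e|=Q_2^2-1$, where $Q_1,Q_2\ge5$ are prime powers and are the two neighbours of a power of $2$. One of them is a power of $3$, so $\{Q_1,Q_2\}=\{7,9\}$. This is impossible, because $q$ and $|T_{p'}|$ both divide $|T^e|$.

By Step 1 we may assume that $1\ne B'=B_1\le H$. Put $\Gamma=N/B_1$.

\emph{Step 2. There is a normal subgroup $C<B_1$ of $N$ such that $\omega$ has a proper summand isomorphic to $k[H/C]^{|N:H|}$.}

If $\Gamma=1$, then $N=H\le T$. Take $C=1$ if $H$ is a $2$-group and $C=H_2$ otherwise, and use \eqref{reg}. If $\Gamma\ne1$, take $C=1$. The faithful weights of $T_\pi$ give a free $kH$-summand of rank
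\begin{equation}\label{rank}
|N:H|\cdot|T_{\pi'}:B_1|\cdot|\Aut T_\pi:\Gamma| .
\end{equation}
For $p\notin\pi$ this follows from \eqref{reg}. For $p\in\pi$, the faithful weights of $T_{\pi\setminus\{p\}}$ are permuted semiregularly by $H_p$. They therefore give a projective summand, which is determined by its character.

Let $\widetilde H$ be the stabilizer of $\zeta$ in $N\times\langle*\rangle$. Either $\widetilde H=H$, or $C=1$ and $\widetilde H=H\langle\dagger\rangle$, where $\dagger=t*$ for a $2$-element $t$ of multiplier $-1$. The stabilizer of $\zeta$ in $\Sigma$ is $\widetilde H\langle\phi'\rangle$ with $\phi'=g\sigma$, $g\in N$, $\sigma\in\langle\phi,*\rangle$. Multiplying $g$ by an element of $H$, we always arrange that its $2$-part is trivial or lies outside $H$. Let $\mathcal X$ be the set of rank one idempotents $e\in\End\omega$ with $Ce=eC=\{e\}$ whose conjugates under $\widetilde H/C$ are pairwise orthogonal.

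\emph{Step 3. For a suitable choice of $\phi'$, some $e\in\mathcal X$ is fixed by $\phi'$.}

Let $\mathcal E=\End_H\omega$. If $\widetilde H=H$, then $\mathcal X$ is one orbit of the connected group $\mathcal E^\times$, and the Lang--Steinberg theorem applies.

Otherwise $\dagger$ is an involution of $\mathcal E$. By Step 2 there is an idempotent $i\in\mathcal E$ with $\omega i\cong kH$ and $ii^\dagger=i^\dagger i=0$: choose it modulo the radical, lift $i-i^\dagger$ to a skew element, and take a spectral idempotent. So $\mathcal X\ne\emptyset$. Any two pairs $(e,e^\dagger)$ with $e\in\mathcal X$ are conjugate under some $u\in\mathcal E^\times$, and dividing $u$ by a square root of $uu^\dagger$ makes it unitary. Thus the unitary group of $\mathcal E$ is transitive on $\mathcal X$.

Its components are given by the determinants on the orthogonal simple factors of $\mathcal E/\rad\mathcal E$. Call such a factor \emph{tight} if $i+i^\dagger=1$ in it. The stabilizer of a point of $\mathcal X$ accounts for the determinants of the other factors. We claim that there is at most one tight factor, and that $i$ has rank one in it. Granting this, the identity component has one orbit on $\mathcal X$, or two which are interchanged by $\dagger$ and fixed by $H$. After replacing $\phi'$ by $\phi'\dagger$ if necessary, the Lang--Steinberg theorem applies.

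A tight factor can exist only if \eqref{rank} equals $2$. Then $B_1=T_{\pi'}$ and $\Gamma\cong\Aut T_\pi$. Write $Q=q^n$, so that $\Gamma$ lies in $C_{2n}$ or in $C_n\times C_2$. Suppose an odd prime $s$ divides $|\Gamma|$, and write $Q=Q_1^s$. The $s'$-part of $(Q\pm1)/(Q_1\pm1)$ divides $|T_\pi|$, and its prime factors are $\equiv1\pmod{2s}$. So it is a prime power and is at most $7n/3$. This leaves $|T|=28$ or $126$, and in the second case $|T_\pi|=63$ is too large. Suppose instead that $\Gamma$ is a $2$-group of order at least $4$. Then $|T_\pi|$ is $r$ or $3r$ for a Fermat prime $r\ge5$. We get $(Q+1)/2=r\le2n+1$ if $F$ is a field, and $(\sqrt Q+1)/2=r\le n+1$ if not. Altogether,
\[|\Gamma|=2,\qquad\text{or}\qquad q=3\ \text{ and }\ (|T|,|\Gamma|)\in\{(28,6),(10,4),(80,4)\}.\]

A tight factor belongs to an irreducible character $\psi$ of $H_{p'}$ with $\psi^t=\bar\psi$. Such a $\psi$ is trivial on elements of odd order. If $|\Gamma|$ is $2$ or $6$, then $H_2=T_2$ and $\psi$ is linear. Unless $\psi=\chi_0$ on $T_2$, the weights of $T$ trivial on $T_\pi$ supply a third copy of the projective cover of $\psi$. So the claim holds.

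If $|\Gamma|=4$, then $H=B_1\langle t^2\rangle$, and $\psi$ is a linear character lying over $1$ or $\chi_0$. (For $|T|=80$, note that $t$ or $t^{-1}$ acts on $T$ with exponent $-3$.) Since $\dagger^2=t^2$, the two extensions of a character of $B_1$ cannot both give orthogonal factors. One extension of $1$ has multiplicity $3$, so its factor is orthogonal and not tight. The claim follows again.

\emph{Step 4. Conclusion.}

The idempotent $e$ of Step 3 is separated, and its stabilizer in $\Sigma$ is $C\langle\phi'\rangle$. So each $h\in C_H(\chi_e)$ lies in $C\langle g\rangle$. If $h$ acted nontrivially on $F^e$, it would be exceptional there. But $g_2$ is trivial or moves $\zeta$, so $h$ would also be a square in $\Aut(F^e,*)$, which is impossible. Hence $h$ fixes $e$ and lies in $C<B'$.
\end{proof}

\section{the special terms of a tower}

Let $A$ act on a $q$-group $P$. A \emph{frame} of $P$ in characteristic $p$ is an $A$-invariant abelian $\{2,p\}'$-subgroup of $\{u\in\F_pP:uu^*=1\}$. It preserves every $P$-invariant bilinear map on an $\F_pP$-module. If $P$ is abelian, then $P$ itself is a frame.

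In this section $P$ is nonabelian special of exponent $q$. We write $P=W\times Z$ with $Z=Z(P)$ and with the product defined as in Section 4, and we assume that $A$ preserves $W$.

\begin{proposition}\label{sp}
Let $\Theta\le GL(W)$ be an abelian $\{2,q\}'$-group which preserves commutators and is normalized by $A$. Let $\kappa\ne1$ be a weight of $\Theta$ on $\overline W$, and put $a=\ell_A(\kappa)+\delta(W)$. Let $V$ be a $k[PA]$-module which is faithful for $P$.
\begin{enumerate}
\item[(a)] Some frame of $P$ has a weight $\chi\ne1$ on $V$ with $\ell_A(\chi)\ge a$.
\item[(b)] Every $P$-invariant spanning subset $\Omega$ of $V$ contains a vector of depth at least $a+\delta(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B=C_A(\kappa)$. We freely replace $\kappa$ by a conjugate. If $\delta(W)=1$, then $B_{q'}$ has no nonzero fixed point on $\overline W_\kappa$.

\emph{Step 1. Localization at a character of $Z$.}

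Let $W_1$ be an irreducible $\Theta A$-submodule of $W$ with weight $\kappa$. For a weight $\zeta$ of $Z$ on $V$, let $f$ be the alternating form on $W$ obtained from the commutator. Since $Z$ is faithful, we can choose $\zeta$ so that $C_{W_1}(A_q)\not\le\rad f$. Put
\[D=C_A(\zeta),\qquad N=A_qN_A(\langle\zeta\rangle),\qquad Z_0=\bigcap_{g\in A_q}\ker\zeta^g .\]
By the theorems of Clifford and Maschke, $W_1$ is semisimple under $\Theta N$. Choose an irreducible summand $W_2$ such that $Y=C_{W_2}(A_q)\not\le\rad f$.

Let $V'$ be the sum of the $A_q$-conjugates of $V_\zeta$, and let $v'$ be the projection of $v$ to $V'$. Then $V'$ is a module for $(P/Z_0)A_qD$. If $\delta(V)=1$, it has no nonzero fixed point under $(A_qD)_{p'}$. Suppose that $v\in\Omega$, $C\le D_p$, and that a $C$-invariant form $\varphi$ on $V_\zeta$ has $(\tr_C^{D_p}\varphi)(v_\zeta)\ne0$. Lemma \ref{loc}(a), applied to $Z$, gives $z\in Z$ with
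\begin{equation}\label{red}
d(vz)\ge\ell_{A_{p'}}(v')+\ell(A_p:C).
\end{equation}

\emph{Step 2. The proposition holds if $W_2$ is isotropic for $f$.}

Here $W_2Z/Z_0$ is abelian. Its weights on $V_\zeta$ include a coset of $M=(W_2/W_2\cap\rad f)^*$. The stabilizer $E$ of this coset in $D_{q'}$ fixes some $\nu_0$ in it. We may assume that $\kappa^{-1}$ is a weight of $\overline M$. By Lemma \ref{orb}(c) there is $\eta\in M$ such that $\nu=\nu_0+\eta$ satisfies
\[\ell_{A_{q'}}(\nu)\ge\ell(A_{q'}:B_{q'})+\delta(W).\]
We can arrange that $\nu$ is nontrivial on $Y$. Indeed, if both $\nu_0\pm\eta$ are trivial on $Y$, we add to $\eta$ a nonzero vector of an $E$-complement to the annihilator of $Y$ in $M$.

The group $B_q$ centralizes the $\kappa$-weight space of the semisimple module $\overline W_2$. So $W_2$ is a sum of copies of $\F_q[A_q/B_q]$, and $m(\nu)\ge\ell(A_q:B_q)$. Now argue as in Proposition \ref{ab} for the action of $A_qD$ on $V'$, and then use \eqref{red}. This gives (b).

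Let $c\in\F_pZ$ be the sum of the idempotents of the nontrivial powers of $\zeta$. The $A$-conjugates of the elements $1+(y-1)c$, $y\in W_2Z$, generate a frame. The weight defined by $\nu$ has stabilizer $C_D(\nu)$, which gives (a).

From now on $W_2$ is not isotropic.

\emph{Step 3. $W_2$ is the direct sum of the $N$-conjugates of a plane $(U,F)$. They are perpendicular for all the forms $f^g$, $g\in A_q$. The algebra $F$ is generated by the images of $\Theta$ and $C_{N_N(U)}(F)$.}

On the algebra generated by $\Theta$ and $N_{q'}$ in $\End W_2$, the forms $f^g$ have a common adjoint $*$. Start with the subalgebra generated by $\Theta$. Its minimal self-adjoint idempotents decompose $W_2$ into perpendicular summands, permuted transitively by $N$. Let $U$ be one of them, and let $F$ be the algebra induced on it. Then $U$ is irreducible under $F$ and $N_N(U)$, so the $q$-elements centralizing $F$ act trivially.

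If the centralizer of $F$ in $N_N(U)$ does not act by elements of $F$, nilpotency gives a $q'$-element $g$ in it with $g|_U\notin F$ and $[g,N_N(U)]|_U\subseteq F$. Replace $F$ by $F[g]$, and likewise its conjugates, and repeat. When the process stops, $U$ is a simple module for a crossed product of $F$ with a group of automorphisms. This is a full matrix algebra over the fixed field, so $U$ has rank one over $F$. We choose $U$ with $f|_U\ne0$ and assume that $\kappa$ occurs in $\overline U$. Since $\Theta$ maps nontrivially into $T_{2'}$, the pair $(U,F)$ is a plane. Moreover every element of $N_N(U)$ centralizing $T_{2'}$ lies in $B$.

\emph{Step 4. Part (a) holds.}

Apply Lemma \ref{desc} to the group induced on $U$ by the stabilizer of $U$ and $\langle\zeta\rangle$, and regard $\mathcal K_e$ as a subalgebra of $\F_p[UZ]c$. Its $A$-conjugates commute. The unitary elements of odd order in the algebra they generate with $1$ form a frame. Since $e$ is separated, this frame has a weight $\chi$ on $V_\zeta$ which is $\chi_e$ on $\mathcal K_e$ and on whose weight space the other conjugates of $\mathcal K_e$ vanish. Thus $C_A(\chi)$ fixes $\zeta$, $U$ and $\chi_e$. By Lemma \ref{desc} it lies in $B$, and it equals $B$ only if $B$ centralizes $U$. In that case $\delta(W)=0$.

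For (b), let $H=N_{D_{q'}}(U)$, form $B_1\le B'$ in $H$, and put $m=\ell(A_q:C_{A_q}(U))$. By Step 3,
\begin{equation}\label{base}
m+\ell(A_{q'}:B')\ge a-1,\quad\text{strictly if $B'\ne B_{q'}$ or if $B'$ centralizes $U$.}
\end{equation}
Let $L$ and $F'$ be the fixed points of $N_{A_q}(U)$ in $U$ and in $F$. Then $L$ has rank one over $F'$. For $u\in L$ let $\hat u$ be the sum of its $A_q$-conjugates. The space $Y$ is the direct sum of the $N$-conjugates of $\hat L$, and $Y\cap\rad f=0$.

\emph{Step 5. Part (b) holds if $\hat L$ is isotropic.}

Put $F_1=C_{F_0}(H)$ and $\F=F_1\cap F'$. The forms $f^g(u,u'\gamma)$ on $L$, for $g\in A_q$ and $\gamma\in F_1$, are alternating and $H$-invariant. They are not all zero, as $LF_1$ spans $U$. Since $L$ has dimension $2$ over $F_0\cap F'$, they are $\F$-multiples of one nondegenerate form $f'$.

Write $L=I\oplus L'$ as an $\F H$-module, with $I$ irreducible and, if possible, centralized by $H_{2'}$. Take $\epsilon$ as in Lemma \ref{orb}(d) for $I$. Choose $\eta_1\in I\epsilon$ and $x\in I\epsilon\cup L'\epsilon$ with $f'(x,\eta_1)\ne0$.

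Let $S$ be a Sylow subgroup of $H$. Then $\overline L$ contains $\Ind_{S\cap B_1}^S\beta$, where $\beta$ gives the action of $S\cap B_1$ on $U$. This module embeds in the scalar extension of $\eta_1\F S\oplus L'$. Indeed, if $S/S\cap B_1$ is cyclic, it is multiplicity free. If not, then $S=H_2$ and some element of $S$ inverts $T$. So $B_1$ acts as a $2$-group, $C_L(H_{2'})\ne0$ and $\eta_1\F S=I$.

By \eqref{greedy} and Lemma \ref{orb}(a) there is $\eta_2\in L'$ such that the stabilizer $C$ of $\eta=\eta_1+\eta_2$ in $H$ has $\ell(H:C)\ge\ell(H:B_1)$, strictly unless $B_1$ centralizes $U$. So \eqref{base} gives
\[m+\ell(A_{q'}:C)\ge a.\]
Changing the sign of $\eta_1$ if necessary, we have $f'(x,\eta)\ne0$. By the choice of $\epsilon$, the group $C$ fixes $x$ and is the stabilizer of every vector in $\eta+x\F$. Let $\Delta$ be the set of characters of $Y$ which are given on $\hat L$ by pairing with these vectors under $f'$ and are trivial on the other conjugates of $\hat L$. Each of them is nontrivial on $\hat x$ and has stabilizer $C$ in $D_{q'}$.

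Choose $\gamma\in F_1$ of trace $1$ over $\F$, and let $J$ be the $A_q$-orbit of $x\gamma$. Then $|J|=q^m$ and the sum of $J$ is $\hat x$. As $xF_0$ is isotropic for every $f^g$, the span $Y_1\cong\F_q[J]$ is an abelian subgroup of $P/Z_0$. So is $Y$. Moreover $C$ centralizes $Y_1$, and $Y_1$ preserves the sum $V'_\Delta$ of the weight spaces of $Y$ on $V'$ with weights in $\Delta$.

Take $\nu\in\Delta$ and a nonzero $C_p$-invariant form $\varphi$ on $(V_\zeta)_\nu$. Choose $v\in\Omega$ whose component $v_0$ there has $\varphi(v_0)\ne0$. Apply Lemma \ref{aff} to $Y_1$ and $v'$, obtaining $y_1\in Y_1$ with $\ell_{A_q}(v'y_1)\ge m$ and as large as possible. The form $\varphi^{y_1}$ is again $C_p$-invariant and belongs to a weight in $\Delta$. Next apply Lemma \ref{loc}(a) to $Y$, $A_qD$ and $v'y_1$. We get $y\in Y$ such that $C_{A_\circ}(v'y_1y)\le C$ and $\tr_{C_p}^{D_p}\varphi^{y_1}$ does not vanish on $v'y_1y$. Since $y$ commutes with $A_q$, \eqref{red} gives a vector of depth at least $m+\ell(A_{q'}:C)\ge a$.

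Suppose that its depth is exactly $a$. Then $C_\circ$ fixes $v_0$, and some $C_{A_q}(j)$ fixes $v'Y_1$ pointwise. Project $v'$ to the fixed points of $C_\circ$ in $V'_\Delta$, and take a nonzero component $w$ for a weight of $Y_1$. This weight is nontrivial on $\hat x$, so its stabilizer in $A_q$ is $C_{A_q}(j)$, which fixes $w$. The sum of the $A_q$-conjugates of $w$ is therefore nonzero. Hence $A_qC_\circ$ fixes a nonzero vector of $V'$ having a weight in $\Delta$. The $A_\circ$-conjugates of this vector are independent, so $\delta(V)=0$.

\emph{Step 6. Part (b) holds if $\hat L$ is not isotropic.}

Let $f(\hat u,\hat u')\ne0$, and write $\hat u=\sum u_1^g$ with $u_1\in U$ and with $g$ running over the cosets of $C_{A_q}(U)$ in $A_q$. Then $\zeta$ is nontrivial on $\prod[u_1,\hat u']^g$, so $m(\zeta)\ge m$. The group $D_q$ permutes the terms of $\sum f(u_1^g,\hat u')$, so it fixes the coset of some nonzero term. Replacing $U$ by an $A_q$-conjugate, we may therefore assume that $D_q$ centralizes $U$.

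Let $R$ be the sum of the $D$-conjugates of $U$, a nondegenerate space. Let $W_3$ be the sum of the $A_p$-conjugates of $R$. It is centralized by $D_q$. Put $V_0=[V_\zeta,D_q]$ if this is nonzero, and $V_0=V_\zeta$ otherwise. In the second case $\delta(V)=1$ implies $C_{V_0}(D_\circ)=0$. Choose $v\in\Omega$ with nonzero component $v_0$ in $V_0$. We may assume that \eqref{stab} holds for $v_0$, $W_3$ and $D_\circ$, with $E$ and $X$ as there. Put $b=\ell\big((B_1)_\circ:C_{H_\circ}(U)\big)$, and let $y_0\in R$ be given by Lemma \ref{row} for $D_\circ$.

We now choose a self-adjoint idempotent $\epsilon\in\F_qE$ and a nonempty set $\mathcal G$, obtained from a coset of $W_3\epsilon$ by removing at most one affine subspace, such that
\[C_E(y+X)\le C_E(y_0+X)\quad\text{for all }y\in\mathcal G.\]
\begin{enumerate}
\item[(i)] If $B'_\circ$ centralizes $U$, then $C_R(E)\ne0$. Take the idempotent of the trivial module, and $\mathcal G=y_0+W_3\epsilon$.
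\item[(ii)] If not, and $B'_p=D_p$, take $\epsilon=0$ and $\mathcal G=\{y_0\}$.
\item[(iii)] Otherwise put $n=|D_p:B'_p|$. Then $n\ge3$, and $n\ge5$ if $q=3$. The group $D_p$ permutes the weight lines of the conjugates of $F$ in orbits of length $n$. So $R\cong R_0^n$ as an $E$-module, and $R_0$ is symplectic because $n$ is odd. For each pair of dual irreducible modules, $M=R/R\cap X$ contains at least half as many copies as $R$ does. A module and its dual are isomorphic $E$-sets, since each subgroup has the same number of fixed points on both. By Lemma \ref{orb}(b), $M$ therefore has a regular vector $y_1$ lying in a proper submodule. Choose an $E$-homomorphism $\rho$ from $W_3/X$ to an irreducible module with $\rho(y_1)=0\ne\rho(M)$. Take $\epsilon$ as in Lemma \ref{orb}(d) for this module, and $\mathcal G=\{y_1+y:y\in W_3\epsilon,\ \rho(y)\ne0\}$. An element of $E$ fixing $y_1+y+X$ fixes $\rho(y)$, hence $y$, hence $y_1+X$.
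\end{enumerate}

The space $R\epsilon$ is nondegenerate and $D_p$-invariant. In cases (i) and (iii) it is nonzero, and its scalar extension contains $\Ind_{B'_p}^{D_p}\beta$, where $\beta\neq1$ unless $B'_p$ centralizes $U$. Let $C\le D_p$ be given by Lemma \ref{span}. In case (ii) let $C=D_p$.

Under $R\epsilon$, $Z$ and $D_p$, the module $V_0$ has a series whose factors are isomorphic to $\omega_{R\epsilon}$. Let $V^{(i)}$ be the sum of the $A_p$-conjugates of its $i$th term. Let $i$ be least such that the projection of $vy$ to $\sum_{g\in A_p}V_0^g$ lies in $V^{(i)}$ for all $y\in\mathcal G$. For some $y\in\mathcal G$ and $g\in A_p$, the component of $vy$ in $V_0^g$ lies outside $V^{(i-1)}$.

The vectors $y'\in(R\epsilon)^g$ with $y+y'\notin\mathcal G$ lie in a proper affine subspace. So by Lemma \ref{span} we may assume that $\tr_{C^g}^{D_p^g}\varphi$ is nonzero on this component, for some $C^g$-invariant form $\varphi$ on the $i$th factor of $V_0^g$. Apply Lemma \ref{loc}(b) to $Z$, the weight $\zeta^g$ and the form $\tr_{C^g}^{A_p}\varphi$, extended from $V^{(i)}$ to $V$. We obtain $w=vyz\in\Omega$ with
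\[m(w)\ge\ell(A_p:C),\qquad \ell_{A_q}(w)\ge m,\qquad \ell_{A_\circ}(w)\ge\ell(A_\circ:B'_\circ)+b .\]
The second inequality is strict if $[V_\zeta,D_q]\ne0$. Otherwise, by Lemma \ref{row}, the third is strict provided that $\delta(V)=1$, $B'=B_1$ and $b\le1$.

It remains to add these inequalities and use \eqref{base}. If $b\ge2$, then $d(w)\ge a+1$. If $B'=B_1$ and $b=1$, then $d(w)\ge a+\delta(V)$. If $B'=B_1$ and $b=0$, we are in case (i). Then either $\ell(C)<\ell(B'_p)$ or $B'$ centralizes $U$, and again $d(w)\ge a+\delta(V)$.

Finally let $B'\ne B_1$ and $b\le1$. By Step 3 the exceptional involution moves the image in $F$ of some $2$-element $t\in B$. Their commutator shows that $b=1$ and that $(B_1)_\circ$ acts as $\pm1$. So $t\notin D$, and $B'\ne B_{q'}$. Hence $d(w)\ge a+1$, which completes the proof.
\end{proof}

\section{bounding the fitting height}

Following Turull \cite{T84}, an \emph{$A$-tower} of height $h$ is a sequence $S_1,\dots,S_h$ of $A$-invariant subgroups with the following properties. Each $S_i$ is a $p_i$-group with $p_i\ne p_{i+1}$, and $S_i$ normalizes $S_j$ for $i<j$. The groups $P_h=S_h$ and $P_i=S_i/C_{S_i}(P_{i+1})$ are nontrivial.

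\begin{proof}[Proof of Theorem \ref{B}]
The group $G$ is solvable by the Feit--Thompson theorem. Since $A$ normalizes a Sylow system, $G$ has an $A$-tower of height $h=h(G)$; see \cite{GE,T84}. Choose one with $\sum|S_i|$ minimal, and put $V_i=P_i/\Phi(P_i)$.

Then $P_1$ is an irreducible $A$-module. Let $i>1$, and assume that $V_{i-1}$ is irreducible under $AS_1\cdots S_{i-2}$. Suppose that $S_{i-1}$ acts nontrivially on a proper $AS_1\cdots S_{i-1}$-invariant subgroup of $P_i$. The kernel of this action in $P_{i-1}$ lies in $\Phi(P_{i-1})$, so replacing $S_i$ by the preimage of this subgroup gives a smaller tower. Hence there is no such subgroup. By the Hall--Higman reduction \cite{HH}, $V_i$ is irreducible and $P_i$ is elementary abelian or special of exponent $p_i$. Also $[P_i,P_{i-1}]=P_i$ and $[\Phi(P_i),P_{i-1}]=1$. For the addition $x+y=xy[y,x]^{1/2}$ on $P_i$, the sum of the nontrivial irreducible $P_{i-1}$-submodules is an $A$-invariant complement to $\Phi(P_i)$, as required in Section 5.

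Put $n_i=\delta(V_1)+\dots+\delta(V_i)$ and $P_0=1$. We prove the following by induction.
\begin{itemize}
\item[$(\mathrm O_i)$] Every $P_{i-1}$-invariant spanning set of nonzero vectors in $V_i^*$ contains a vector of depth at least $n_i$.
\item[$(\mathrm F_i)$] If $i<h$, some frame of $P_i$ has a weight $\chi\ne1$ on $\overline V_{i+1}$ with $\ell_A(\chi)\ge n_i$.
\end{itemize}
The statement $(\mathrm O_1)$ is clear. Let $i<h$ and suppose that $P_i$ is abelian. Its nontrivial weights on $\overline V{}^*_{i+1}$ span $V_i^*$ and are permuted by $P_{i-1}$. By $(\mathrm O_i)$ one of them has depth at least $n_i$. This gives $(\mathrm F_i)$, and Proposition \ref{ab} gives $(\mathrm O_{i+1})$. If $P_i$ is nonabelian, then $i>1$, and the frame in $(\mathrm F_{i-1})$ preserves the commutator map of $P_i$. So Proposition \ref{sp} gives $(\mathrm F_i)$ and $(\mathrm O_{i+1})$.

By $(\mathrm O_h)$ we have $n_h\le\ell(A)$. Downward induction shows that $S_i\cap S_{i+1}\cdots S_h$ centralizes $P_{i+1}$, so $V_i$ is a quotient of $S_i\cdots S_h/S_{i+1}\cdots S_h$. Each $V_i$ with $\delta(V_i)=0$ has a trivial $A$-composition factor. Hence $h-n_h\le\mathbf c(S_1\cdots S_h;A)\le\mathbf c(G;A)$, and the theorem follows.
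\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and the Corollary]
Let $G$ be solvable with $C_G(A)=1$. Then $A$ is a Carter subgroup of $GA$. A system normalizer of $GA$ covers $GA/G$ and lies in a Carter subgroup, so $A$ is a system normalizer. Thus $A$ normalizes a Sylow system of $G$. For each Sylow $r$-subgroup $S$ in this system we have $C_S(A_{r'})=1$, so $\mathbf c(G;A)=0$. Theorem \ref{A} now follows from Theorem \ref{B}.

For the Corollary, apply Theorem \ref{A} to an $A$-invariant Hall $2'$-subgroup $K$, and use the inequality $h(G)\le h(K)+2\ell_2(G)$ of \cite[Lemma 4.1]{CJS}.
\end{proof}

\begin{example}\label{ex}
A standard construction shows that Theorem \ref{A} is best possible. Let $A=A_0>\dots>A_n=1$ be a chief series, and put $G_0=1$. Suppose that $G_{i-1}$ has been constructed and is centralized by $A_{i-1}$. Choose an odd prime $p_i$ different from $p_{i-1}$ and from $|A_{i-1}:A_i|$. Put
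\[M_i=\big[\,\F_{p_i}[G_{i-1}\rtimes A/A_i],\,A_{i-1}\big],\qquad G_i=M_i\rtimes G_{i-1}.\]
Then $F(G_i)=M_i$ and $C_{M_i}(A)=0$. So $G_n$ has odd order, $C_{G_n}(A)=1$ and $h(G_n)=\ell(A)$. The primes $p_i$ may divide $|A|$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BH} S. D. Bell and B. Hartley, A note on fixed-point-free actions of finite groups, Quart. J. Math. Oxford (2) 41 (1990), 127--130.

\bibitem{Be} T. R. Berger, Nilpotent fixed point free automorphism groups of solvable groups, Math. Z. 131 (1973), 305--312.

\bibitem{CF} R. Carter and P. Fong, The Sylow $2$-subgroups of the finite classical groups, J. Algebra 1 (1964), 139--151.

\bibitem{CJS} C. Casolo, E. Jabara and P. Spiga, On the Fitting height of factorised soluble groups, J. Group Theory 17 (2014), 911--924.

\bibitem{Da} E. C. Dade, Carter subgroups and Fitting heights of finite solvable groups, Illinois J. Math. 13 (1969), 449--514.

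\bibitem{EG08} G. Ercan and \.I. \c{S}. G\"ulo\u{g}lu, Fixed point free action on groups of odd order, J. Algebra 320 (2008), 426--436.

\bibitem{EG} G. Ercan and \.I. \c{S}. G\"ulo\u{g}lu, Noncoprime cyclic actions: a best possible bound, arXiv:2612.43996.

\bibitem{EGKR} G. Ercan, \.I. \c{S}. G\"ulo\u{g}lu, M. Y. K{\i}zmaz and D. O. Revin, Some special coprime actions and their consequences, arXiv:2105.10807.

\bibitem{Ge} P. G\'erardin, Weil representations associated to finite fields, J. Algebra 46 (1977), 54--101.

\bibitem{GE} \.I. \c{S}. G\"ulo\u{g}lu and G. Ercan, Fixing size and Fitting height, arXiv:2606.07242.

\bibitem{HH} P. Hall and G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, Proc. London Math. Soc. (3) 6 (1956), 1--42.

\bibitem{Ja} E. Jabara, The Fitting length of finite soluble groups II: fixed-point-free automorphisms, J. Algebra 487 (2017), 161--172.

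\bibitem{Ko} L. G. Kov\'acs, Semigroup algebras of the full matrix semigroup over a finite field, Proc. Amer. Math. Soc. 116 (1992), 911--919.

\bibitem{St} R. Steinberg, Endomorphisms of linear algebraic groups, Mem. Amer. Math. Soc. 80 (1968).

\bibitem{T84} A. Turull, Fitting height of groups and of fixed points, J. Algebra 86 (1984), 555--566.

\bibitem{T86} A. Turull, Fixed point free action with regular orbits, J. Reine Angew. Math. 371 (1986), 67--91.

\bibitem{TY} A. Turull and Y. Yang, their proof of the coprime conjecture, cited here from \cite{EG}, where it is reference 13.

\end{thebibliography}

\end{document}
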